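\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\E}{\mathbb E}\newcommand{\di}{\mathrm d}
\newcommand{\one}{\mathbf 1}\newcommand{\cZ}{\mathcal Z}\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}\newcommand{\sC}{\mathsf C}\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Ad}{Ad}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\title{Generalized hydrodynamics for the focusing Ablowitz-Ladik lattice of arbitrary rank, and the matrix NLS equation}
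\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Euler-scale hydrodynamic limit of the focusing Ablowitz-Ladik lattice with a $p\times q$ matrix field, for independent random initial data with slowly varying law. The result holds for all $p,q$ and all macroscopic times, with no smallness assumption. The limit consists of $p+q-1$ densities of states in the complex plane, which solve the equations of generalized hydrodynamics coupled by the Cartan matrix $A_{p+q-1}$. We obtain the analogous limit for the focusing matrix Nonlinear Schr\"odinger equation, in particular for the Manakov system, started from a random field.
\end{abstract}

\section{Introduction}

Fix $p,q\ge1$ and put $m=p+q$. The non-Abelian Ablowitz-Ladik (AL) lattice \cite{APT,Caf} consists of the equations
\begin{equation}\label{eq:QR}
\begin{split}
\dot Q_n&=i\big[Q_{n+1}(I-R_nQ_n)+(I-Q_nR_n)Q_{n-1}\big],\\
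\dot R_n&=-i\big[R_{n+1}(I-Q_nR_n)+(I-R_nQ_n)R_{n-1}\big],
\end{split}
\end{equation}
for $Q_n\in\C^{p\times q}$, $R_n\in\C^{q\times p}$, $n\in\Z$. If $p=q=1$, the choices $R_n=\overline Q_n$ and $R_n=-\overline Q_n$ give the defocusing and the focusing integrable discretizations of the Nonlinear Schr\"odinger equation (NLS).

We study the focusing real form for general $p,q$. It is best written in terms of unitary matrices
\[
A_n=\begin{pmatrix}a_n&b_n\\c_n&d_n\end{pmatrix}\in U(m),\qquad \alpha^L_n=a_n^{-1}b_n,\qquad \alpha^R_n=b_nd_n^{-1},
\]
where $a_n$ is $p\times p$ and invertible, and $\sum_n\|A_n-I\|<\infty$. The equations of motion are
\begin{equation}\label{eq:AL}
\dot A_n=i\big(\widehat\alpha^L_{n+1}A_n+A_n\widehat\alpha^R_{n-1}\big),\qquad
\widehat\alpha=\begin{pmatrix}0&\alpha\\ \alpha^*&0\end{pmatrix}.
\end{equation}
One recovers \eqref{eq:QR} by setting
\[
Q_n=(a_na_{n-1}\cdots)^{-1}b_n(d_{n-1}d_{n-2}\cdots),\qquad R_n=(d_nd_{n-1}\cdots)^{-1}c_n(a_{n-1}a_{n-2}\cdots).
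\]
For $p=q=1$ this gives $R_n=-\overline Q_n$. The case $p=1$, $q=2$ is a discretization of the Manakov system.

\paragraph{Conserved quantities.}
The mass at site $n$ is $\fm_n=-\log|\det a_n|^2$, which equals $\log(1+|Q_n|^2)$ in the scalar case. The total mass is conserved, and solutions are global. Let $Z=\diag(I_p,zI_q)$ and
\[
T_n(z)=A_nZ,\qquad
B_n(z)=i\begin{pmatrix}0&\alpha_n^L-z\alpha^R_{n-1}\\ \alpha_n^{L*}-z^{-1}\alpha_{n-1}^{R*}&-(z+z^{-1})I_q\end{pmatrix}.
\]
Then \eqref{eq:AL} is the zero curvature equation
\begin{equation}\label{eq:Lax}
\dot T_n=B_{n+1}T_n-T_nB_n .
\end{equation}
These facts are checked in Appendix \ref{app}. The spectral parameter will range over the unit disc $\D$, and $\D^*=\D\setminus\{0\}$.

The Lax equation $\psi_{n+1}=T_n\psi_n$ on a finite window has $m-1$ kinds of spectrum. For $1\le k\le m-1$, one can require $\psi$ to lie in a subspace of dimension $k$ at the left end, and in one of codimension $k$ at the right end. Let $\tau_k$ denote the leading principal minor of order $k$, and $T$ the transfer matrix of the window. The eigenvalues are then the zeros of $\tau_k(O_+T(z)O_-)$, where $O_\pm\in U(m)$ encode the two subspaces. We call them eigenvalues of \emph{species} $k$.

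We consider the following initial states, where $N\to\infty$ is the scale parameter.

\begin{assumption}\label{ass}
$A_n(0)=I$ for $n\notin[0,N-1]$. The matrices $A_0(0),\dots,A_{N-1}(0)$ are independent, and $A_n(0)$ has density $w_{n/N}$ with respect to Haar measure. The densities $(w_x)_{x\in[0,1]}$ are uniformly bounded, and $x\mapsto w_x$ is continuous in the Sobolev space $W^{2,1}(U(m))$ except for finitely many jumps.
\end{assumption}

Examples are the local Gibbs states $w_x\propto|\det a|^{2\beta(x)}$, with $\beta>0$ continuous or piecewise constant. They are the focusing counterparts of the product ensembles of \cite{MM}. We do not assume that the initial state is in local equilibrium.

Let $L_k(x;z)$ be the sum of the $k$ largest Lyapunov exponents of $T_n(z)\cdots T_1(z)$, when the $A_n$ are \textit{i.i.d.} with density $w_x$. Thus $L_0=0$ and $L_m=q\log|z|$. For $1\le k\le m-1$ and $z\in\D^*$, define the densities of states and the Lyapunov gaps by
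\[
\nu_k(x;z)=\frac1{2\pi}\Delta_zL_k(x;z),\qquad g_k=2L_k-L_{k-1}-L_{k+1}.
\]
They are continuous in $z$, with $\nu_k\ge0$ and $g_k>0$, see Proposition \ref{prop:L}. The initial state enters the limit only through
\begin{equation}\label{eq:F}
y_k^0(x;z)=\int_0^xg_k(s;z)\,\di s,\qquad F_k(z,y)=\int_0^1\nu_k(s;z)\,\one_{\{y^0_k(s;z)\le y\}}\,\di s .
\end{equation}
Let $\sC_{k\ell}=2\cdot\one_{k=\ell}-\one_{|k-\ell|=1}$ be the Cartan matrix of type $A_{m-1}$, and put
\[
G(z,w)=\log\left|\frac{1-\overline wz}{z-w}\right|,\quad G\mu(z)=\int_\D G(z,w)\mu(w)\,\di^2w,\quad
\varphi(x,t;z)=x\log|z|+t\im(z+z^{-1}).
\]
The hydrodynamic equations, in integrated form, are the following system. Given $(x,t)\in\R^2$, the unknowns are functions $\mu_k=\mu_k(x,t;\cdot)$ on $\D^*$, and
\begin{equation}\label{eq:GHD}
\mu_k(z)=F_k\big(z,y_k(z)\big),\qquad y_k=-\one_{k=p}\,\varphi(x,t;\cdot)-\sum_{\ell=1}^{m-1}\sC_{k\ell}\,G\mu_\ell,\qquad 1\le k\le m-1 .
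\end{equation}
Our main result says that $\mu_k(x,t;\cdot)$ counts the eigenvalues of species $k$ located to the left of site $xN$ at time $tN$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, the system \eqref{eq:GHD} has a unique solution for each $(x,t)$, and $\mu_k$ is nondecreasing in $x$. For $t\in\R$ and $x<x'$, write $n=\lfloor xN\rfloor$, $n'=\lfloor x'N\rfloor$ and $\mu_k^{x,x',t}=\mu_k(x',t;\cdot)-\mu_k(x,t;\cdot)$. Let $T=T_{n'-1}\cdots T_n$ be the transfer matrix at time $tN$. As $N\to\infty$, the following holds for $1\le k\le m-1$.
\begin{enumerate}[a.]
\item Almost surely, for all $x,x',t$,
\[
\frac1N\log\|\Lambda^kT(z)\|\longrightarrow (k-p)_+(x'-x)\log|z|-G\mu_k^{x,x',t}(z)\qquad\text{in }L^1(\D).
\]
\item Almost surely, for all $x,x',t$,
\[
\frac1N\sum_{n\le j<n'}\fm_j(tN)\longrightarrow 2\int_\D\log\frac1{|z|}\;\mu_p^{x,x',t}(z)\,\di^2z .
\]
\item For all $x,x',t$ and almost every $(O_-,O_+)$, the empirical measure $\frac1N\sum_\zeta\delta_\zeta$ of the zeros of $\tau_k(O_+TO_-)$ converges almost surely to $\mu_k^{x,x',t}(z)\,\di^2z$, vaguely on $\D^*$.
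\end{enumerate}
\end{theorem}

For bounded initial fields, \eqref{eq:GHD} can be differentiated. This gives the usual form of generalized hydrodynamics.

\begin{theorem}\label{thm:PDE}
Assume in addition that all $w_x$ are supported in $\{\|a^{-1}\|\le R\}$. Then $\mu_k(\cdot,\cdot\,;z)$ is Lipschitz, and $\rho_k=\partial_x\mu_k\ge0$ equals $\nu_k\one_{x\in[0,1]}$ at $t=0$. There are bounded functions $v_k(x,t;z)$ such that
\begin{equation}\label{eq:cont}
\partial_t\rho_k+\partial_x(v_k\rho_k)=0
\end{equation}
in the sense of distributions and, almost everywhere on $\{\rho_k>0\}$,
\begin{equation}\label{eq:veff}
\one_{k=p}\Big(v_k(z)\log\frac1{|z|}-\im(z+z^{-1})\Big)=\sum_{\ell}\sC_{k\ell}\int_\D G(z,w)\big(v_k(z)-v_\ell(w)\big)\rho_\ell(w)\,\di^2w .
\end{equation}
\end{theorem}

\begin{remark}
Species $p$ consists of the solitons, that is, the eigenvalues of the Lax operator on the line. For $m=2$ it is the only one, and \eqref{eq:cont}--\eqref{eq:veff} is the kinetic equation of a soliton gas \cite{EK}. The other $m-2$ species carry no mass and have no bare velocity, but they enter the equation for $v_p$. They play the role of the magnons of the nested Bethe ansatz. Under Assumption \ref{ass} none of them is absent, by Proposition \ref{prop:L}.
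\end{remark}

In the last section we prove the analogue of Theorem \ref{thm:main} for the focusing matrix NLS equation with a random initial field, which is the setting of integrable turbulence \cite{Zak}. We do not treat the defocusing matrix lattice, and we do not prove convergence of local statistics to a generalized Gibbs ensemble.

Generalized hydrodynamics was proposed in \cite{BCDF,CDY}, and extended to nested quantum models in \cite{ID}. Its integrated form goes back to \cite{DSY}, see also \cite{HD}. For the scalar defocusing AL lattice the equations were formulated by Spohn \cite{Spohn}. Their static input, the density of states, was obtained by Grava and Mazzuca \cite{GrM}, and by Mazzuca and Memin \cite{MM} through a large deviations principle. The latter paper is the starting point of this one. In the focusing case the Lax matrix is not normal, and its density of states was explored numerically in \cite{GGGM}.

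Derivations from the dynamics are known for hard rods \cite{BDS} and for the box-ball system \cite{CrS}. The closest result to ours is that of Aggarwal and Nicoletti \cite{AN}. They treat the Toda lattice with independent data at sufficiently small density, and obtain all local charges and the quasiparticle trajectories. Soliton gases with prescribed scattering data are analysed in \cite{GGJM,CFWYZ,Doyon}. All these models have rank one. To our knowledge, no derivation from random fields has appeared for a focusing equation, or for a Hamiltonian system of higher rank.

The proof borrows several ideas. We use the eigenfunctions of Beals and Coifman \cite{BC}. We move poles from one column to another with Blaschke products, as in \cite{DKKZ}, and we select these poles through a problem in potential theory, in the spirit of \cite{LL}. Subharmonicity of Lyapunov exponents is taken from \cite{CS}. For the Toda lattice, the link between norming constants and Lyapunov exponents appears in \cite{Agg,AN}. The main new ingredient is a non-resonance estimate for the zeros of all the minors of a random transfer matrix. It determines the norming constants. A maximum principle then solves the inverse problem up to factors $e^{o(N)}$ at all times, so no probabilistic estimate on the evolved state is needed.

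Section \ref{sec:L} deals with the Lyapunov exponents, and Section \ref{sec:eq} with the system \eqref{eq:GHD}. In Section \ref{sec:scat} we determine the scattering data of the initial state. Theorems \ref{thm:main} and \ref{thm:PDE} are proved in Section \ref{sec:proof}, and Section \ref{sec:NLS} treats the matrix NLS equation. The appendix contains the technical verifications.

\section{Lyapunov exponents and densities of states}\label{sec:L}

Our probabilistic estimates rest on a joint negative moment of the minors. It is essential that the exponent, here $3/2$, is larger than $1$. Products over $k$ run from $1$ to $m-1$.

\begin{lemma}\label{lem:Haar}
If $A$ is Haar distributed on $U(m)$, then $\E\prod_k|\tau_k(A)|^{-3/2}=2^{m(m-1)}$.
\end{lemma}

\begin{proof}
For an integer $s\ge0$, $\prod_k\tau_k^s$ is the diagonal matrix coefficient of a unit highest weight vector of weight $s(m-1,\dots,1,0)$. Schur orthogonality and Weyl's dimension formula give $\E\prod_k|\tau_k|^{2s}=(1+s)^{-m(m-1)/2}$. Hence $\prod_k|\tau_k|^2\in[0,1]$ has the law of a product of $m(m-1)/2$ independent uniform variables on $[0,1]$. Take its moment of order $-3/4$.
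\end{proof}

\begin{lemma}\label{lem:cut}
Let the $A_n$ be independent with uniformly bounded densities. Given sites $n_0<\dots<n_r$, called cuts, put $P_0=T_{n_0}$, $P_j=T_{n_j}\cdots T_{n_{j-1}+1}$, $X=P_r\cdots P_0$ and $\cE_k=\prod_j\|\Lambda^kP_j\|$. Then, for $z\in\D^*$,
\[
|\tau_k(X)|\le\|\Lambda^kX\|\le\cE_k,\qquad \E\prod_k\big(\cE_k/|\tau_k(X)|\big)^{3/2}\le C^{r+1},
\]
where $C$ depends only on $m$ and on the bound on the densities.
\end{lemma}

\begin{proof}
The first two inequalities are clear. Let $\mathbf e=e_1\wedge\dots\wedge e_k$. Suppose that $X_0$ is a unitary matrix $O$ times an upper triangular one, and that $P=O''DO'$ is a singular value decomposition, with $D$ decreasing. Then for every matrix $A$ and every $k$,
\begin{equation}\label{eq:step}
\begin{split}
|\tau_k(AX_0)|&=|\tau_k(AO)|\,\|\Lambda^kX_0\,\mathbf e\|,\\
\|\Lambda^k(PAX_0)\,\mathbf e\|&\ge|\tau_k(O'AO)|\,\|\Lambda^kP\|\,\|\Lambda^kX_0\,\mathbf e\|.
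\end{split}
\end{equation}
The matrices $A_{n_j}^{-1}P_j$ do not involve the cuts, and $\|\Lambda^kZ\mathbf e\|=\|\Lambda^kP_0\|$. Iterating \eqref{eq:step} gives $|\tau_k(X)|\ge\cE_k\prod_{j}|\tau_k(O_j'A_{n_j}O_j)|$. The unitary matrices $O_j,O_j'$ depend neither on $k$ nor on $A_{n_j},A_{n_{j+1}},\dots,A_{n_r}$. Integrate over the cuts from the last to the first, using Lemma \ref{lem:Haar}.
\end{proof}

For \textit{i.i.d.} data with density $w_x$, put $L_k^{(h)}=h^{-1}\E\log\|\Lambda^k(T_h\cdots T_1)\|$, so that $L_k=\inf_hL_k^{(h)}=\lim_hL_k^{(h)}$. Lemma \ref{lem:cut} with a cut every $h$ sites and Jensen's inequality give
\begin{equation}\label{eq:Lh}
L_k\le L_k^{(h)}\le L_k+C/h\qquad\text{on }\D^*.
\end{equation}

\begin{proposition}\label{prop:L}
For $1\le k\le m-1$ the following holds.
\begin{enumerate}[i.]
\item $U_k:=(k-p)_+\log|z|-L_k$ extends continuously to $\overline\D$, vanishes on $\partial\D$, and equals $G\nu_k$.
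\item $L_k$ is $C^2$ on $\D^*$, $g_k>0$, and $\nu_k(x;\cdot)\not\equiv0$.
\item If $w_x$ is supported in $\{\|a^{-1}\|\le R\}$, then $\nu_p(x;z)=0$ for $|z|\le r_0:=1/(8R^2)$.
\end{enumerate}
The functions $U_k,\nu_k,g_k$ are jointly continuous in $(x,z)$, apart from the jumps of $w_x$.
\end{proposition}

\begin{proof}
Points ii and iii are proved in Appendix \ref{app}. For point i, note that $z^{-h(k-p)_+}\Lambda^k(T_h\cdots T_1)$ is a polynomial in $z$. Its norm is at most $1$ in $\D$, and equals $1$ on $\partial\D$. By Lemma \ref{lem:cut} with a cut at every site, the moment of order $-3/2$ of this norm is at most $C^h$. By Fatou's lemma this also holds at $z=0$. Hence $(k-p)_+\log|z|-L_k^{(h)}$ is superharmonic in $\D$, zero on $\partial\D$, and continuous in $z\in\overline\D$ and in $w_x\in L^1$. By \eqref{eq:Lh}, the same is true of $U_k$. So $U_k$ is the Green potential of its Riesz measure. This measure has no atom at $0$, since $U_k$ is bounded.
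\end{proof}

\section{The hydrodynamic equations}\label{sec:eq}

Put $\bar\nu_k=\int_0^1\nu_k\,\di x$ and $\bar U_k=G\bar\nu_k$. Since $g_k>0$, the function $F_k(z,\cdot)$ is Lipschitz, and it increases from $0$ to $\bar\nu_k(z)$. If $0\le\mu\le\bar\nu_k$, then $G\mu$ is continuous. Indeed $G\mu$ and $G(\bar\nu_k-\mu)$ are lower semicontinuous, and their sum is continuous.

We call $-\varphi$ the \emph{source} of \eqref{eq:GHD}, and allow other continuous sources.

\begin{lemma}\label{lem:comp}
Let $(\mu,y)$ and $(\mu',y')$ solve \eqref{eq:GHD} with sources $s$ and $s'$. If $s'-s$ is nonnegative and superharmonic on $\D^*$, then $y_k\le y_k'$ and $\mu_k\le\mu_k'$ for all $k$.
\end{lemma}

\begin{proof}
We use Kato's inequality $\Delta u^+\ge\one_{\{u>0\}}\Delta u$, valid if $u$ is continuous and $\Delta u$ is a measure. (Mollification gives $\Delta\Phi(u)\ge\Phi'(u)\Delta u$ for smooth convex $\Phi$, and one lets $\Phi'\uparrow\one_{(0,\infty)}$.)

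Put $u_k=y_k-y_k'$ and $f_k=\mu_k-\mu_k'$, with $f_0=f_m=0$. Then $\Delta u_k\ge2\pi(2f_k-f_{k-1}-f_{k+1})$. Since $F_k$ is monotone, $\one_{\{u_k>0\}}f_k=f_k^+$. Therefore
\[
\Delta u_k^+\ge2\pi\big(2f_k^+-f_{k-1}^+-f_{k+1}^+\big).
\]
Summing over $k$ shows that $\sum_ku_k^+$ is subharmonic on $\D^*$. It is at most $C\sum_\ell\bar U_\ell$, so it is bounded and vanishes on $\partial\D$. By the maximum principle it is zero.
\end{proof}

\begin{proposition}\label{prop:wp}
For each $(x,t)$ the system \eqref{eq:GHD} has a unique solution. Both $y_k$ and $\mu_k$ are nondecreasing in $x$, and $\mu_k(x,0;z)=\int_0^1\nu_k(s;z)\one_{s\le x}\,\di s$.
\end{proposition}

\begin{proof}
Write $\mu_k=\theta_k\bar\nu_k$ with $0\le\theta_k\le1$. The set of such $\theta$ is convex, and it is compact and metrizable in the weak-$*$ topology of $\prod_kL^\infty(\bar\nu_k)$. Convergence in this set implies pointwise convergence of $G\mu_\ell$, hence of $F_k(z,y_k(z))/\bar\nu_k(z)$. The Schauder-Tychonoff theorem gives a solution.

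Uniqueness and monotonicity follow from Lemma \ref{lem:comp}, because $-\log|z|$ is positive and harmonic on $\D^*$. Finally, Proposition \ref{prop:L} gives $g_k=-\one_{k=p}\log|z|-\sum_\ell\sC_{k\ell}G\nu_\ell$, so the stated function solves \eqref{eq:GHD} at $t=0$.
\end{proof}

\section{Scattering data of the initial state}\label{sec:scat}

In this section $t=0$. For an interval $J\subset[0,1)$ with rational endpoints, let $X_J$ be the ordered product of the $T_n$ with $n/N\in J$. Let $\cZ_k^J$ be the multiset of zeros of $\tau_k(X_J)$ in $\D^*$, and put $H_k^J=\int_JL_k\,\di x$. We omit $J$ when $J=[0,1)$, and set
\[
\delta_k(z)=z^{-N(k-p)_+}\tau_k(X(z)),\qquad\delta_0=1 .
\]
These are polynomials, bounded by $1$ on $\overline\D$.

\subsection{Absence of resonances}

\begin{lemma}\label{lem:input}
Almost surely, for all $J$, all $k$ and all compact $K\subset\D^*$,
\begin{gather}
\log\|\Lambda^kX_J\|\le NH_k^J+o(N)\quad\text{uniformly on }K,\label{eq:up}\\
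\int_K\prod_k\big|\tau_k(X_J)e^{-NH_k^J}\big|^{-3/2}\,\di^2z\le e^{o(N)},\label{eq:int}\\
\log|\delta_k(0)|\ge-N\bar U_k(0)-o(N).\label{eq:zero}
\end{gather}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:cut} to $X_J$, with cuts every $h$ sites and at both ends. Then $\log\cE_k$ is a sum of independent functions, which are bounded and Lipschitz on $K$ uniformly in $N$. By Hoeffding's inequality and the Borel-Cantelli lemma, $N^{-1}\log\cE_k\to\int_JL_k^{(h)}\di x$ uniformly on $K$. By Markov's inequality and Borel-Cantelli, eventually
\[
\int_K\prod_k\big(\cE_k/|\tau_k(X_J)|\big)^{3/2}\di^2z\le N^2C^{N/h+2}.
\]
Letting $h\to\infty$ and using \eqref{eq:Lh} gives \eqref{eq:up} and \eqref{eq:int}.

For \eqref{eq:zero}, divide each $\Lambda^kT_n$ by $z^{(k-p)_+}$ and repeat the argument at the single point $z=0$. The moment bound persists by Fatou's lemma. The summands of $\log\cE_k$ have bounded exponential moments, as seen in the proof of Proposition \ref{prop:L}, so Bernstein's inequality replaces Hoeffding's.
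\end{proof}

From now on we work on this event. No other information on the initial data will be used.

\begin{proposition}\label{prop:NR}
For all $J$, $k$ and compact $K\subset\D^*$, the following holds.
\begin{enumerate}[i.]
\item $N^{-1}\sum_{\zeta\in\cZ_k^J}\delta_\zeta$ converges vaguely on $\D^*$ to $\int_J\nu_k\,\di x$.
\item With $\cZ$ the union of $\cZ^J_1,\dots,\cZ^J_{m-1}$ as multisets,
\[
\lim_{\eta\to0}\limsup_{N\to\infty}\max_{\zeta\in\cZ\cap K}\frac1N\sum_{\zeta'\in\cZ\setminus\{\zeta\}}\log_+\frac{\eta}{|\zeta-\zeta'|}=0 .
\]
In particular, the zeros in $K$ are simple and at distance at least $e^{-o(N)}$ from all other zeros of all species.
\item Uniformly on $K$, $\ \log|\tau_k(X_J(z))|=NH_k^J(z)+\log\min\{1,\dist(z,\cZ_k^J)\}+o(N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop $J$. By \eqref{eq:up}, \eqref{eq:int} and Jensen's inequality, $N^{-1}\log|\tau_k|\to H_k$ in $L^1_{\rm loc}(\D^*)$. Taking Laplacians gives point i.

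Fix $\varepsilon>0$ and a compact neighbourhood $K_1\subset\D^*$ of $K$. If $\eta$ is small and $N$ is large, the mean of $\log|\tau_k|$ over the circle of radius $\eta$ around any $z\in K_1$ is within $\varepsilon N/m$ of $NH_k(z)$. The upper bound is \eqref{eq:up}. The lower bound follows from the $L^1$ convergence, since circle means of subharmonic functions dominate disc means. Jensen's formula gives
\begin{equation}\label{eq:Jensen}
\Big|\log|\tau_k(z)|-NH_k(z)+\sum_{\zeta\in\cZ_k}\log_+\frac\eta{|z-\zeta|}\Big|\le\frac{\varepsilon N}m,\qquad z\in K_1 .
\end{equation}
Together with \eqref{eq:int}, this yields
\[
\int_{K_1}\exp\Big(\frac32\sum_{\zeta'\in\cZ}\log_+\frac\eta{|z-\zeta'|}\Big)\di^2z\le e^{4\varepsilon N}.
\]
Restrict this integral to the disc of radius $r=e^{-5\varepsilon N}$ around $\zeta\in\cZ\cap K$. Taking logarithms, we find
\[
\frac32\sum_{\zeta'\in\cZ\setminus\{\zeta\}}\log_+\frac\eta{|\zeta-\zeta'|+r}\le\Big(4+10-\frac{15}2\Big)\varepsilon N+O(1).
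\]
So the sum is at most $\frac{13}3\varepsilon N+O(1)$. A zero $\zeta'$ within distance $r$ of $\zeta$ would alone contribute $5\varepsilon N-O(1)$, so there is none. Thus $|\zeta-\zeta'|+r\le2|\zeta-\zeta'|$, and point ii follows.

Finally, let $\zeta\in\cZ_k$ be the zero nearest to $z$. Then $|z-\zeta'|\ge|\zeta-\zeta'|/2$ for the other $\zeta'\in\cZ_k$. By point ii on $K_1$, they contribute at most $\varepsilon N$ to \eqref{eq:Jensen} when $\eta$ is small. This proves point iii.
\end{proof}

\subsection{Norming constants}

Let $V(z)$ be the upper triangular matrix with unit diagonal such that $XV$ is lower triangular. We denote columns by a subscript. By Cramer's rule, the entries of $\tau_{j-1}(X)V_j$ are minors of $X$ up to sign. In particular $V_{k,k+1}=-\tau_k^\sharp(X)/\tau_k(X)$, where $\tau^\sharp_k$ is the minor with rows $1,\dots,k$ and columns $1,\dots,k-1,k+1$.

Let $\zeta\in\cZ_k$ lie in a fixed compact set, with $N$ large. The residue of $V_{k+1}$ at $\zeta$ lies in the span of $e_1,\dots,e_k$, and is annihilated by the first $k-1$ rows of $X(\zeta)$. Since $\tau_{k-1}(X(\zeta))\neq0$, it is a multiple of $V_k(\zeta)$:
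\begin{equation}\label{eq:res}
\Res_\zeta V_{k+1}=\gamma_\zeta V_k(\zeta),\qquad \gamma_\zeta=-\frac{\tau_k^\sharp(X)}{\partial_z\tau_k(X)}\Big|_{z=\zeta},\qquad \xi_\zeta:=-\frac1N\log|\gamma_\zeta| .
\end{equation}
Let $\Gamma_k$ be the image of $\nu_k(s;z)\,\di^2z\,\di s$ under $(z,s)\mapsto(z,y_k^0(s;z))$. It gives no mass to the graph of any Borel function $y$. The $z$-marginal of its restriction to $\{\xi\le y(z)\}$ has density $F_k(z,y(z))$.

\begin{proposition}\label{prop:norm}
$N^{-1}\sum_{\zeta\in\cZ_k}\delta_{(\zeta,\xi_\zeta)}\to\Gamma_k$ vaguely on $\D^*\times[-\infty,\infty]$.
\end{proposition}

\begin{proof}
Fix a rational $x\in(0,1)$ and write $X=X''X'$ with $X'=X_{[0,x)}$. Accordingly, $H_k=H_k'+H_k''$. Consider
\[
f=\Lambda^kX'(e_1\wedge\dots\wedge e_k),\qquad f^\sharp=\Lambda^kX'(e_1\wedge\dots\wedge e_{k-1}\wedge e_{k+1}).
\]
Orthogonalizing the columns of $X'$ shows that $f,f^\sharp$ span a parallelogram of area
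\[
\|X'e_1\wedge\dots\wedge X'e_{k-1}\|\,\|X'e_1\wedge\dots\wedge X'e_{k+1}\|.
\]
Apply to $f,f^\sharp$ the linear forms $\langle\mathbf e,\cdot\rangle$ and $\langle\mathbf e,\Lambda^kX''\cdot\rangle$, and take the $2\times2$ determinant. At $\zeta\in\cZ_k$ the entry $\tau_k(X)$ vanishes, so
\begin{equation}\label{eq:Pl}
|\tau_k(X')|\,|\tau_k^\sharp(X)|\le\|\Lambda^kX''\|\,\|\Lambda^{k-1}X'\|\,\|\Lambda^{k+1}X'\| .
\end{equation}
By transposition, the same holds with $X'$ and $X''$ exchanged, and $\tau_k^\sharp(X^{\mathsf T})$ in place of $\tau^\sharp_k(X)$.

The Desnanot-Jacobi identity gives $\tau_k^\sharp(X)\tau_k^\sharp(X^{\mathsf T})=-\tau_{k-1}(X)\tau_{k+1}(X)$ at $\zeta$. By Proposition \ref{prop:NR}, $|\partial_z\tau_k(X)|=e^{NH_k+o(N)}$ and $|\tau_{k\pm1}(X)|=e^{NH_{k\pm1}+o(N)}$ there. Hence, uniformly for $\zeta$ in compact sets,
\[
\tfrac1N\log|\tau_k^\sharp(X)|=H_k-\xi_\zeta+o(1),\qquad \tfrac1N\log|\tau_k^\sharp(X^{\mathsf T})|=H_k-y_k^0(1;\zeta)+\xi_\zeta+o(1).
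\]
Inserting this and \eqref{eq:up} in \eqref{eq:Pl} and in its transpose, we get
\begin{align*}
\tfrac1N\log|\tau_k(X'(\zeta))|&\le H_k'(\zeta)+\xi_\zeta-y_k^0(x;\zeta)+o(1),\\
\tfrac1N\log|\tau_k(X''(\zeta))|&\le H_k''(\zeta)-\xi_\zeta+y_k^0(x;\zeta)+o(1).
\end{align*}
If $\xi_\zeta<y_k^0(x;\zeta)-\varepsilon$, Proposition \ref{prop:NR}.iii forces $\tau_k(X')$ to have a zero within $e^{-\varepsilon N/2}$ of $\zeta$. By point ii, different $\zeta$ give different zeros. If $\xi_\zeta>y_k^0(x;\zeta)+\varepsilon$, the same holds for $\tau_k(X'')$.

Let $\Gamma$ be a subsequential limit. Its $z$-marginal is $\bar\nu_k$. By the above and Proposition \ref{prop:NR}.i, its restrictions to $\{\xi<y_k^0(x;z)\}$ and $\{\xi>y_k^0(x;z)\}$ have marginals at most $\int_0^x\nu_k$ and $\int_x^1\nu_k$. Since $y_k^0$ is strictly increasing, the second bound at rationals $x'\uparrow x$ shows that the first is an equality. These equalities determine the conditional law of $\xi$ given $z$, so $\Gamma=\Gamma_k$.
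\end{proof}

\section{Proof of the main results}\label{sec:proof}

By \eqref{eq:Lax}, for $z\ne0$ there is a unique matrix $\Psi_n(t;z)$ with $\Psi_{n+1}=T_n\Psi_n$, $\dot\Psi_n=B_n\Psi_n$ and $\Psi_0(0)=I$. Set
\[
E=\diag\big(I_p,\;z^ne^{-it(z+1/z)}I_q\big),\qquad M=\Psi_n(t)\,V\,E^{-1}.
\]
The next lemma is the only input from the dynamics. Its proof is in Appendix \ref{app}.

\begin{lemma}\label{lem:Jost}
For all $n,t,j$, the column $\delta_{j-1}M_j$ is holomorphic on $\overline\D$, with norm at most $\sqrt m$. Moreover $|\det M|=1$, and $\|M_1\wedge\dots\wedge M_p\|=\prod_{j\le n-2}|\det a_j(t)|$ at $z=0$.
\end{lemma}

\begin{proposition}\label{prop:RH}
Let $(\mu,y)$ solve \eqref{eq:GHD} at $(x,t)$, let $n/N\to x$, and let $\varepsilon>0$. For large $N$ there are finite Blaschke products $\cB_1,\dots,\cB_{m-1}$ with the following properties. Put $\cB_0=\cB_m=1$, take $M$ at site $n$ and time $tN$, and let $Y$ have columns $Y_j=M_j\cB_{j-1}/\cB_j$.
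\begin{enumerate}[i.]
\item $|N^{-1}\log|\cB_k|+G\mu_k|$ is at most $C\varepsilon$, both at $z=0$ and in $L^1(\D)$.
\item $N^{-1}\log\|Y\|\ge0$ is at most $C\varepsilon$, both at $z=0$ and in $L^1(\D\setminus\mathcal D)$.
\end{enumerate}
Here $C$ depends only on $m$. The set $\mathcal D$ has area $o(1)$ and stays in a compact subset of $\D^*$.
\end{proposition}

\begin{proof}
\emph{Choice of the Blaschke products.} The measure $\Gamma_k$ does not charge the graph of $y_k$, and $\int G(0,z)\,\di\Gamma_k=\bar U_k(0)$. So there are a compact annulus $K\subset\D^*$ and $\kappa>0$ such that
\begin{equation}\label{eq:good}
\int_{\{z\in \operatorname{int}K,\ |\xi-y_k(z)|>5\kappa\}}G(0,z)\,\di\Gamma_k>\bar U_k(0)-\varepsilon\qquad\text{for all }k.
\end{equation}
We call $\zeta\in\cZ_k$ \emph{good} if $(\zeta,\xi_\zeta)$ lies in this domain of integration. By Dini's theorem, there is a larger annulus $K'$ with $G(\bar\nu_k\one_{\D\setminus K'})\le\min(\varepsilon,\kappa/4)$. Define
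\[
S_k=\{\zeta\in\cZ_k\cap K':\ \xi_\zeta\le y_k(\zeta)\},\qquad\cB_k(z)=\prod_{\zeta\in S_k}\frac{z-\zeta}{1-\overline\zeta z}.
\]
By Proposition \ref{prop:norm} and \eqref{eq:GHD}, $N^{-1}\sum_{S_k}\delta_\zeta\to\mu_k\one_{K'}$ weakly. This proves point i.

Next split $G(z,w)$ into $\log_+(\eta/|z-w|)$ and a continuous kernel. The first part is controlled at the zeros by Proposition \ref{prop:NR}.ii. Its integral against $\bar\nu_\ell$ tends to $0$ uniformly as $\eta\to0$, because $\bar U_\ell$ is continuous. Hence, uniformly over good $\zeta$ of any species,
\begin{equation}\label{eq:pot}
\Big|\frac1N\sum_{\zeta'\in S_\ell\setminus\{\zeta\}}G(\zeta,\zeta')-G\mu_\ell(\zeta)\Big|\le\frac\kappa4+o(1).
\end{equation}

\emph{The residues are small.} Let $\zeta\in\cZ_k$ be good. By \eqref{eq:res}, $\Res_\zeta M_{k+1}=\tilde\gamma M_k(\zeta)$, where
\[
N^{-1}\log|\tilde\gamma|=-\xi_\zeta-\one_{k=p}\varphi(x,t;\zeta)+o(1).
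\]
Only one column of $Y$ has a pole at $\zeta$. It is simple, and
\[
\Res_\zeta Y_{k+1}=\frac{\tilde\gamma\,\cB_k^2}{\cB_{k-1}\cB_{k+1}}\,Y_k\Big|_\zeta\quad(\zeta\notin S_k),\qquad
\Res_\zeta Y_k=\frac{\cB_{k-1}\cB_{k+1}}{\tilde\gamma\,(\partial_z\cB_k)^2}\,Y_{k+1}\Big|_\zeta\quad(\zeta\in S_k).
\]
By \eqref{eq:pot} and the definition of $y_k$, the coefficient has modulus at most
\[
\exp N\big(-|\xi_\zeta-y_k(\zeta)|+\kappa+o(1)\big)\le e^{-3\kappa N}
\]
in both cases.

\emph{The other poles.} Let $\sigma$ be $\prod_k\delta_k$ divided by the Blaschke product over all good zeros. It is holomorphic and $|\sigma|\le1$. By \eqref{eq:zero}, \eqref{eq:good} and Proposition \ref{prop:norm}, $|\sigma(0)|\ge e^{-m\varepsilon N}$. By Lemma \ref{lem:Jost}, $W=\sigma Y$ has poles only at the good zeros, and its columns have norm at most $\sqrt m$ on $\partial\D$. Since $\sigma$ is scalar, $W$ satisfies the same residue relations as $Y$.

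\emph{Maximum principle.} Let $\mathcal D$ be the union of the discs of radius $e^{-\kappa N}$ around the $O(N)$ good zeros. They are disjoint by Proposition \ref{prop:NR}.ii. Let $\omega$ be the supremum of $\max_j\|W_j\|$ on $\D\setminus\mathcal D$. The column on the right of each residue relation is holomorphic in the corresponding disc. So all residues have norm at most $e^{-3\kappa N}\omega$, and the sum of the principal parts is $O(Ne^{-2\kappa N})\,\omega$ outside $\mathcal D$. After subtracting it we can apply the maximum principle on $\D$, which gives
\[
\omega\le\sqrt m+O(Ne^{-2\kappa N})\,\omega .
\]
Thus $\|Y\|\le C/|\sigma|$ outside $\mathcal D$. Also $\|Y\|\ge1$, because $|\det Y|=1$. Point ii follows, since $-\int_\D\log|\sigma|\le-\pi\log|\sigma(0)|$ by subharmonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion is Proposition \ref{prop:wp}. Apply Proposition \ref{prop:RH} at $(x,t)$ and at $(x',t)$, marking the latter with primes. Since $V$ does not depend on the site,
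\[
T=\Psi_{n'}\Psi_n^{-1}=Y'DY^{-1},\qquad D=Z^{n'-n}\diag\Big(\frac{\cB'_j\,\cB_{j-1}}{\cB'_{j-1}\cB_j}\Big)_{j=1}^m .
\]
We have $\|Y^{-1}\|\le\|Y\|^{m-1}$, and likewise for $Y'$. So $N^{-1}\log\|\Lambda^kT\|$ and $N^{-1}\log\|\Lambda^kD\|$ differ by $O(\varepsilon)$ in $L^1(\D\setminus(\mathcal D\cup\mathcal D'))$. The excluded set is negligible, since $N^{-1}\log\|\Lambda^kT\|$ is bounded on compact subsets of $\D^*$.

Let $\mathcal H_k$ be the limit claimed in point a, with $\mu_0=\mu_m=0$, and put $h_j=\mathcal H_j-\mathcal H_{j-1}$. Then $N^{-1}\log|D_{jj}|=h_j+O(\varepsilon)$ in $L^1$. Moreover $h_k-h_{k+1}=y_k'-y_k\ge0$ by Proposition \ref{prop:wp}. So the sum of the $k$ largest $h_j$ is $\mathcal H_k$. Letting $\varepsilon\to0$ proves point a.

By Lemma \ref{lem:Jost},
\[
\sum_{j\le n-2}\fm_j(tN)=-2\log|\cB_p(0)|-2\log\|Y_1\wedge\dots\wedge Y_p(0)\| .
\]
The last norm lies between $\|Y(0)\|^{-q}$ and $\|Y(0)\|^p$. Hence the left side is $2NG\mu_p(0)+o(N)$ whenever $n/N\to x$. This is point b.

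For point c, take $O_\pm$ Haar distributed and independent of everything else. By \eqref{eq:step} and Lemma \ref{lem:Haar}, the ratio $\|\Lambda^kT\|/|\tau_k(O_+TO_-)|\ge1$ has a bounded moment of order $3/2$. By Borel-Cantelli and Jensen's inequality, its logarithm is almost surely $O(\log N)$ in $L^1(\D)$. So $N^{-1}\log|\tau_k(O_+TO_-)|\to\mathcal H_k$ in $L^1$. Take Laplacians and apply Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PDE}]
By Proposition \ref{prop:L}.iii, $F_p(z,\cdot)=0$ for $|z|\le r_0$. So $\mu$ is unchanged if we replace the source by
\[
s_{x,t}(z)=-x\log\max(|z|,r_0)-t\,\big(1-\max(|z|,r_0)^{-2}\big)\im z .
\]
This function is bounded, zero on $\partial\D$, and harmonic off the circle $|z|=r_0$. Across that circle its radial derivative jumps by $-x/r_0-2t\sin(\arg z)/r_0^2$. It is therefore superharmonic and nonnegative when $x\ge v_*|t|$, where $v_*=2/r_0$.

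Let $x'-x\ge v_*|t'-t|$. Lemma \ref{lem:comp} and the positivity of the entries of $\sC^{-1}$ give
\[
\mu_k(x',t')\ge\mu_k(x,t),\qquad 0\le G\mu_k(x',t')-G\mu_k(x,t)\le(\sC^{-1})_{kp}\,s_{x'-x,\,t'-t}.
\]
Every displacement is a difference of two such displacements of comparable size. So $G\mu_k$, $y_k$ and $\mu_k=F_k(z,y_k)$ are Lipschitz in $(x,t)$ for each $z$, and $|\partial_t\mu_k|\le v_*\rho_k$.

Put $v_k=-\partial_t\mu_k/\rho_k$ where $\rho_k>0$, and $v_k=0$ elsewhere. Then \eqref{eq:cont} holds, and the initial value is given by Proposition \ref{prop:wp}. Since $\mu_k$ is a Lipschitz function of $y_k$, their gradients are parallel almost everywhere. Thus $(\partial_t+v_k\partial_x)y_k=0$ almost everywhere on $\{\rho_k>0\}$. By Fubini's theorem we may differentiate under the integral in $G\mu_\ell$, and this identity becomes \eqref{eq:veff}.
\end{proof}

\section{The matrix NLS equation}\label{sec:NLS}

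\subsection{Random initial fields}

The focusing matrix NLS equation for $\psi(x,t)\in\C^{p\times q}$ is
\begin{equation}\label{eq:NLS}
i\partial_t\psi+\partial_x^2\psi+2\psi\psi^*\psi=0 .
\end{equation}
It conserves the mass $\int\Tr\psi\psi^*$ and is mass subcritical, so Schwartz data have global Schwartz solutions. It is the compatibility condition of $\partial_x\Psi=\mathcal U\Psi$ and $\partial_t\Psi=B\Psi$, where
\[
\mathcal U=\begin{pmatrix}0&\psi\\-\psi^*&i\lambda I_q\end{pmatrix},\qquad
B=\lambda\,\mathcal U+i\begin{pmatrix}\psi\psi^*&\partial_x\psi\\ \partial_x\psi^*&-\psi^*\psi\end{pmatrix}.
\]
Fix a real $\chi\in C_c^\infty(0,1)$, not identically zero, and a partition of $[0,1]$ into finitely many intervals. We take
\[
\psi(x,0)=\sum_{n=0}^{N-1}\alpha_n\,\chi(x-n),
\]
where the $\alpha_n\in\C^{p\times q}$ are independent. Each has a bounded, compactly supported density, which depends only on the interval containing $n/N$.

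Let $T_n(\lambda)$ be the transfer matrix across $[n,n+1]$, for $\lambda$ in the upper half-plane $\mathbb H$. Define $L_k$ and $g_k$ as before, and let $\nu_k=\frac1{2\pi}\Delta L_k$, which is now a measure. We read \eqref{eq:F} and \eqref{eq:GHD} with densities taken relative to $\bar\nu_k$, and with
\[
G(\lambda,w)=\log\left|\frac{\lambda-\overline w}{\lambda-w}\right|,\qquad\varphi(x,t;\lambda)=-x\im\lambda-t\im(\lambda^2).
\]

\begin{theorem}\label{thm:NLS}
The system \eqref{eq:GHD} has a unique solution. Let $t\in\R$ and $x<x'$, and let $T$ be the transfer matrix across $[xN,x'N]$ at time $tN$. Then, in probability,
\begin{gather*}
\frac1N\log\|\Lambda^kT\|\longrightarrow-(k-p)_+(x'-x)\im\lambda-G\mu_k^{x,x',t}\qquad\text{in }L^1_{\rm loc}(\mathbb H),\\
\int_x^{x'}\Tr(\psi\psi^*)(sN,tN)\,\di s\longrightarrow2\int_{\mathbb H}\im\lambda\;\di\mu_p^{x,x',t}(\lambda).
\end{gather*}
\end{theorem}

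\subsection{Proof of Theorem \ref{thm:NLS}}

We follow the lattice proof with $z=e^{i\lambda}$. Put $\hat\chi(\lambda)=\int\chi(x)e^{i\lambda x}\di x$. The role of $\D^*$ is played by $\mathbb H^*=\{\lambda\in\mathbb H:\hat\chi(\lambda)\hat\chi(-\lambda)\ne0\}$, whose complement in $\mathbb H$ is discrete. The base point $0$ is replaced by a fixed $\lambda_*\in\mathbb H^*$. The random unitary matrices are replaced by the following lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:sub}
Fix one of the laws of the $\alpha_n$. Each point of $\mathbb H^*$ has a compact neighbourhood $\mathcal N$ for which there are an integer $d$ and a ball $\mathcal O\subset(\C^{p\times q})^d$ of positive probability with the following property. Given $(\alpha_1,\dots,\alpha_d)\in\mathcal O$, the matrix $S=e^{-i\lambda dq/m}T_d\cdots T_1$ has a bounded, compactly supported density on $SL_m(\C)$, uniformly in $\lambda\in\mathcal N$.
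\end{lemma}

\paragraph{Potentials.}
For the transfer matrix $T$ of an interval of length $l$, the function $z^{-l(k-p)_+}\Lambda^kT$ is entire, contractive on $\mathbb H$ and unitary on $\R$. Also $\|T^{-1}\|\le e^{l\im\lambda}$. So $U_k$ is superharmonic, as the increasing limit of its approximants along $h=2^j$, and $0\le U_k\le m\im\lambda$.

Suppose that $\|\psi\|,\|\partial_x\psi\|\le R$ on the interval. The matrix $u=T_{21}T_{11}^{-1}$ starts from $0$, and
\[
\partial_xu=i\lambda u-\psi^*-u\psi u,\qquad\partial_xT_{11}=\psi u\,T_{11}.
\]
For $\im\lambda\ge2R$ this gives $\|u\|\le2R/\im\lambda$ and $\|T_{11}^{-1}\|\le e^{Rl}$. By Duhamel's formula it also gives, for $l\ge1$ and large $\eta$,
\begin{equation}\label{eq:trace}
-\log|\tau_p(T(i\eta))|=\frac1\eta\int\Tr\psi\psi^*+O_R(l/\eta^2).
\end{equation}
The initial field satisfies such a bound with a deterministic $R$. Hence $U_k\le pR$ for $\im\lambda\ge2R$. So $U_k$ is bounded and vanishes on $\R$. It follows that $U_k=G\nu_k$ and that $\nu_k$ has no atoms. By Lemma \ref{lem:sub} the transfer matrices generate a Zariski dense subsemigroup of $PGL_m(\C)$, so $g_k>0$ on $\mathbb H^*$, as in Appendix \ref{app}.

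\paragraph{Cuts.}
Fix $\mathcal N$ small enough for all the laws, and let $h$ be large. Consider the groups of $d$ consecutive cells that start at a multiple of $h$ and share one law. Call a group a cut if its coefficients lie in $\mathcal O$. Split $X_J$ after each cut, and let $\cE_k$ be the product of the norms of $\Lambda^k$ over the pieces.

Condition on the positions of the cuts and on the coefficients outside them. Lemma \ref{lem:Haar} and the $QR$ decomposition give $\E\prod_k|\tau_k(O'SO)|^{-3/2}\le C$ for each cut and all unitary $O,O'$. The two end pieces are unitary up to triangular factors, which change $|\tau_k|$ by at most $e^{Cl_0}$, where $l_0$ is their total length. Therefore \eqref{eq:step} bounds the conditional mean of $\prod_k(\cE_k/|\tau_k(X_J)|)^{3/2}$ by $C^{N/h+l_0+1}$ on $\mathcal N$.

Apart from a bounded number of pieces with tight lengths, which include the end pieces, the pieces within each interval of the partition are \textit{i.i.d.} with geometric lengths. By the law of large numbers in $C(\mathcal N)$, $N^{-1}\log\cE_k$ converges uniformly, in probability, to $\int_JL_k^{(h)}\di x$. Here $L_k^{(h)}$ is the mean of $\log\|\Lambda^kP\|$ over one piece $P$, divided by its mean length. The moment bound gives \eqref{eq:Lh} on $\mathcal N$, so $L_k$ is continuous on $\mathbb H^*$. As in Lemma \ref{lem:input}, it also gives \eqref{eq:up}, \eqref{eq:int}, and \eqref{eq:zero} at $\lambda_*$, in probability. Every subsequence has a further subsequence along which they hold almost surely, and we work along it.

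\paragraph{The inverse problem.}
Section \ref{sec:eq} applies as it stands. Indeed $F_k(\lambda,\cdot)$ is continuous, and the maximum principle holds for bounded subharmonic functions on $\mathbb H^*$. Propositions \ref{prop:NR} and \ref{prop:norm} are local in the spectral parameter, and are unchanged.

Take $E=\diag(I_p,e^{i(\lambda x+\lambda^2t)}I_q)$. The two Jost solutions of a Schwartz potential are holomorphic on $\mathbb H$, and continuous and contractive on its closure. So the proof of Lemma \ref{lem:Jost} shows that $\delta_{j-1}M_j$ is holomorphic and bounded on $\mathbb H$, with norm at most $\sqrt m$.

In Proposition \ref{prop:RH}, use the Blaschke factors $(\lambda-\zeta)/(\lambda-\overline\zeta)$ and compact sets $K\subset K'\subset\mathbb H^*$ whose boundaries are null for all $\bar\nu_k$. The potential of $\bar\nu_k\one_{\mathbb H\setminus K'}$ is small on $K$ by Dini's theorem, and in $L^1_{\rm loc}$ by dominated convergence. The matrix $W$ is bounded at infinity, so the maximum principle applies. Finally, $-\log|\sigma(\lambda_*)|$ controls $-\log|\sigma|$ in $L^1_{\rm loc}$. The proof of Theorem \ref{thm:main}.a now gives the first limit.

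\paragraph{The mass.}
The function $-\log\|\Lambda^pT\|$ is nonnegative and superharmonic, so it dominates the Green potential of its Riesz measure. It is also at most $-\log|\tau_p(T)|$. Let $\eta\to\infty$ in \eqref{eq:trace} at fixed $N$, and note that $\eta G(i\eta,w)\to2\im w$. By Fatou's lemma, the mass of the window is at least the integral of $2\im w$ against that Riesz measure. The first limit then gives
\begin{equation}\label{eq:masslow}
\liminf_N\int_x^{x'}\Tr(\psi\psi^*)(sN,tN)\,\di s\ge2\int\im w\;\di\mu_p^{x,x',t}.
\end{equation}
Let $\bar\fm$ be the limit of the total mass divided by $N$. Since $\tau_p(X)$ has no zeros in $\{\im\lambda\ge2R\}$, Proposition \ref{prop:NR} shows that $\bar\nu_p$ is supported in $\{\im w\le2R\}$. Together with \eqref{eq:trace}, it also shows that $\eta\,G\bar\nu_p(i\eta)=\bar\fm+O(1/\eta)$ for $i\eta\in\mathbb H^*$. As $G(i\eta,w)\le2\eta\im w/|i\eta-w|^2$, we obtain $\bar\fm\le2\int\im w\,\di\bar\nu_p$.

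Finally $y_p\to\pm\infty$ as $x\to\pm\infty$, so $\mu_p^{-l,l,t}$ increases to $\bar\nu_p$ as $l\to\infty$. Apply \eqref{eq:masslow} to $[-l,x]$ and $[x',l]$, use conservation of mass, and let $l\to\infty$. This gives the matching upper bound on $[x,x']$. \qed

\appendix
\section{Technical Results}\label{app}

\subsection*{Lax pair and global existence}
Unitarity gives $\alpha^{L*}=-d^{-1}c$, $\alpha^{R*}=-ca^{-1}$ and $|\det d|=|\det a|$. The coefficients of $iz$ and $iz^{-1}$ in $B_{n+1}A_n-A_nZB_nZ^{-1}$ are
\[
\begin{pmatrix}0&-\alpha_n^R\\0&-I\end{pmatrix}A_n-A_n\begin{pmatrix}0&0\\ \alpha_n^{L*}&-I\end{pmatrix},\qquad
\begin{pmatrix}0&0\\-\alpha_n^{R*}&-I\end{pmatrix}A_n-A_n\begin{pmatrix}0&\alpha_n^L\\0&-I\end{pmatrix}.
\]
Both vanish, and the constant term is the right side of \eqref{eq:AL}. This proves \eqref{eq:Lax}.

The vector field \eqref{eq:AL} is locally Lipschitz in $\ell^1$ and preserves unitarity. Moreover
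\[
\frac{\di}{\di t}\log\det a_n=i\Tr\big(\alpha_n^L\alpha_{n-1}^{R*}-\alpha_{n+1}^L\alpha_n^{R*}\big),
\]
so the total mass is conserved. This bounds $\|a_n^{-1}\|$ and $\|d_n^{-1}\|$ uniformly. The vector field then grows linearly in $\ell^1$, and solutions are global.

\subsection*{Proof of Proposition \ref{prop:L}, points ii and iii}
We use the following theorem of Guivarc'h-Raugi and Goldsheid-Margulis, see \cite[Chapter 10]{BQ}. If the support of a compactly supported law on $PGL_m(\C)$ generates a semigroup that is Zariski dense over $\R$, then the $m$ Lyapunov exponents are distinct.

Here the Zariski closure is a group. It contains $PU(m)Z$, because the support of $w_x$ has positive measure. So it contains $PU(m)$ and $Z$. Since $PU(m)$ is a maximal closed subgroup and $|z|\ne1$, it is the whole group. Thus $g_k>0$.

On continuous functions on the Grassmannian of $k$-planes, consider
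\[
\mathcal P_z\phi(f)=\int\phi(AZf)\,w_x(A)\,\di A .
\]
The map $O\mapsto w_x(\cdot\,O)$ is $C^2$ from $U(m)$ to $L^1$. So $\mathcal P_z$ is compact, and it is $C^2$ in $z$ in operator norm, continuously in $w_x\in W^{2,1}$.

After one step, any given plane is almost surely transversal to the slow Oseledets subspace of the later steps. As $g_k>0$, this implies $\mathcal P_z^n\phi(f)-\mathcal P_z^n\phi(f')\to0$ for all $f,f'$. Hence the fixed vectors of $\mathcal P_z$ are constant. Since $\mathcal P_z$ is a compact contraction, $1$ is an isolated and algebraically simple eigenvalue. Therefore the stationary measure $\pi_z$ is $C^2$ in $z$, continuously in $w_x$. By Furstenberg's formula, so is
\[
L_k(z)=\int\log\frac{\|\Lambda^kZf\|}{\|f\|}\,\pi_z(\di f).
\]
The measure $\pi_z$ is absolutely continuous, so $L_k<\log\|\Lambda^kZ\|$. This means $U_k>0$, and thus $\nu_k\not\equiv0$.

For point iii, note that $T_n$ maps the graph of $u\in\C^{q\times p}$ to the graph of $(c_n+zd_nu)(a_n+zb_nu)^{-1}$. If $|z|\le r_0$ and $\|u\|\le4R$, the inverse exists and the new matrix again has norm at most $4R$. So $\tau_p(T_n\cdots T_1)$ has no zeros in $\{|z|\le r_0\}$. By Lemma \ref{lem:cut} and \eqref{eq:Lh}, $L_p$ is the limit of the uniformly bounded harmonic functions $n^{-1}\E\log|\tau_p(T_n\cdots T_1)|$ there, so it is harmonic. \qed

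\subsection*{Proof of Lemma \ref{lem:Jost}}
Both $T_j$ and $zT_j^{-1}$ are contractions on $\overline\D$, and $\sum_j\|A_j-I\|<\infty$. So the Jost solutions
\[
M^-=\lim_{j\to-\infty}T_{n-1}\cdots T_j\binom{I_p}0,\qquad M^+=\lim_{j\to+\infty}(zT_n^{-1})\cdots(zT_j^{-1})\binom0{I_q}
\]
converge uniformly on $\overline\D$. Use \eqref{eq:Lax} and the limit $B_j\to\diag(0,-i(z+z^{-1})I_q)$ as $|j|\to\infty$. They show that $M^-$ and $z^ne^{-it(z+1/z)}M^+$ solve both linear equations. Comparing at $n=t=0$, we get
\[
\Psi_n(t)\binom I0=M^-,\qquad\Psi_n(t)\,z^NX^{-1}\binom0I=z^ne^{-it(z+1/z)}M^+ .
\]
If $j\le p$, then $V_j=\binom v0$ with $\delta_{j-1}v$ polynomial, and $M_j=M^-v$. If $j>p$, then $XV_j=\binom0{z^Nv}$ for some $v$, and $M_j=M^+v$. The nonzero entries of $\tau_{j-1}(X)XV_j$ are minors of $X$ of order $j$, so they are divisible by $z^{N(j-p)}$. Hence $\delta_{j-1}v$ is again polynomial, with entries bounded by $1$ on $\overline\D$. In both cases $\delta_{j-1}M_j$ is holomorphic at $0$, which is its only possible singularity in $\overline\D$.

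On $\partial\D$ the matrices $\Psi,E,X$ are unitary, which gives the bound $\sqrt m$. The ratio $\det\Psi_n/\det E$ is a product of factors $(\det A_j)^{\pm1}$, so $|\det M|=1$. Finally, $M_1\wedge\dots\wedge M_p=\Lambda^pM^-$, and $M^-=A_{n-1}\binom I0a_{n-2}a_{n-3}\cdots$ at $z=0$. \qed

\subsection*{Proof of Lemma \ref{lem:sub}}
Fix $\lambda\in\mathbb H^*$. For a word $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_d)$ of any length, let $\mathcal W(\boldsymbol\alpha)\subset\mathfrak{sl}_m(\C)$ be the image of the real linear map $S^{-1}\di S$. For concatenated words,
\[
\mathcal W(\boldsymbol\alpha\boldsymbol\alpha')=\mathcal W(\boldsymbol\alpha)+\Ad_{S(\boldsymbol\alpha)^{-1}}\mathcal W(\boldsymbol\alpha').
\]
Hence the span $\mathcal W$ of all these spaces is invariant under every $\Ad_{S(\boldsymbol\alpha)}$. The same formula shows that $\mathcal W(\boldsymbol\alpha)=\mathcal W$ whenever $\dim\mathcal W(\boldsymbol\alpha)$ is maximal.

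Differentiate the invariance at the one-letter word $0$. The normalizer of $\mathcal W$ then contains
\[
\begin{pmatrix}0&\hat\chi(\lambda)\alpha\\-\hat\chi(-\lambda)\alpha^*&0\end{pmatrix},\qquad\alpha\in\C^{p\times q}.
\]
It is also invariant under $\Ad_{S(0)}$, which multiplies the two blocks by $e^{\mp i\lambda}$. These numbers have different moduli, so the normalizer contains both off-diagonal blocks separately. They generate $\mathfrak{sl}_m(\C)$, which is simple as a real Lie algebra. Thus $\mathcal W$ is a nonzero ideal, and $\mathcal W=\mathfrak{sl}_m(\C)$.

So for some $d$ the map $S$ is a submersion at one point, and by analyticity at almost every point. Choose such a point in the support of the law of $(\alpha_1,\dots,\alpha_d)$. The implicit function theorem, with $\lambda$ as a parameter, provides $\mathcal O$ and $\mathcal N$. \qed

\begin{thebibliography}{99}\small
\bibitem{APT} M. J. Ablowitz, B. Prinari, A. D. Trubatch, \emph{Discrete and Continuous Nonlinear Schr\"odinger Systems}, Cambridge University Press, 2004.
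\bibitem{Agg} A. Aggarwal, \emph{Asymptotic scattering relation for the Toda lattice}, preprint, 2025.
\bibitem{AN} A. Aggarwal, M. Nicoletti, \emph{Hydrodynamic limit of the Toda lattice}, arXiv:2611.23805.
\bibitem{BC} R. Beals, R. R. Coifman, \emph{Scattering and inverse scattering for first order systems}, Comm. Pure Appl. Math. 37 (1984).
\bibitem{BQ} Y. Benoist, J.-F. Quint, \emph{Random Walks on Reductive Groups}, Springer, 2016.
\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis, M. Fagotti, \emph{Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents}, Phys. Rev. Lett. 117 (2016).
\bibitem{BDS} C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov, \emph{One-dimensional hard rod caricature of hydrodynamics}, J. Stat. Phys. 31 (1983).
\bibitem{Caf} M. Cafasso, \emph{Matrix biorthogonal polynomials on the unit circle and non-Abelian Ablowitz-Ladik hierarchy}, J. Phys. A 42 (2009).
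\bibitem{CDY} O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, \emph{Emergent hydrodynamics in integrable quantum systems out of equilibrium}, Phys. Rev. X 6 (2016).
\bibitem{CFWYZ} M. Chen, E. Fan, Z. Wang, Y. Yang, L. Zhang, \emph{A dense focusing Ablowitz-Ladik soliton gas and its asymptotics}, arXiv:2603.16696.
\bibitem{CS} W. Craig, B. Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. 50 (1983).
\bibitem{CrS} D. A. Croydon, M. Sasada, \emph{Generalized hydrodynamic limit for the box-ball system}, Comm. Math. Phys. 383 (2021).
\bibitem{DKKZ} P. Deift, S. Kamvissis, T. Kriecherbauer, X. Zhou, \emph{The Toda rarefaction problem}, Comm. Pure Appl. Math. 49 (1996).
\bibitem{Doyon} B. Doyon, \emph{Where solitons are in a KdV soliton gas}, arXiv:2605.18093.
\bibitem{DSY} B. Doyon, H. Spohn, T. Yoshimura, \emph{A geometric viewpoint on generalized hydrodynamics}, Nucl. Phys. B 926 (2018).
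\bibitem{EK} G. A. El, A. M. Kamchatnov, \emph{Kinetic equation for a dense soliton gas}, Phys. Rev. Lett. 95 (2005).
\bibitem{GGJM} M. Girotti, T. Grava, R. Jenkins, K. T.-R. McLaughlin, \emph{Rigorous asymptotics of a KdV soliton gas}, Comm. Math. Phys. 384 (2021).
\bibitem{GGGM} M. Gisonni, T. Grava, G. Gubbiotti, G. Mazzuca, \emph{Discrete integrable systems and random Lax matrices}, arXiv:2206.15371.
\bibitem{GrM} T. Grava, G. Mazzuca, \emph{Generalized Gibbs ensemble of the Ablowitz-Ladik lattice, Circular $\beta$-ensemble and double confluent Heun equation}, Comm. Math. Phys. 399 (2023).
\bibitem{HD} F. H\"ubner, B. Doyon, \emph{Existence and uniqueness of solutions to the generalized hydrodynamics equation}, preprint, 2024.
\bibitem{ID} E. Ilievski, J. De Nardis, \emph{Ballistic transport in the one-dimensional Hubbard model: the hydrodynamic approach}, Phys. Rev. B 96 (2017).
\bibitem{LL} P. D. Lax, C. D. Levermore, \emph{The small dispersion limit of the Korteweg-de Vries equation I}, Comm. Pure Appl. Math. 36 (1983).
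\bibitem{MM} G. Mazzuca, R. Memin, \emph{Large deviations for Ablowitz-Ladik lattice, and the Schur flow}, Electron. J. Probab. 28 (2023), arXiv:2201.03429.
\bibitem{Spohn} H. Spohn, \emph{Hydrodynamic equations for the Ablowitz-Ladik discretization of the nonlinear Schr\"odinger equation}, J. Math. Phys. 63 (2022).
\bibitem{Zak} V. E. Zakharov, \emph{Turbulence in integrable systems}, Stud. Appl. Math. 122 (2009).
\end{thebibliography}
\end{document}
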